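\documentclass[12pt,leqno]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem*{notation}{Standing Notations}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\bn}{\mathbf{n}}
\newcommand{\nr}{\mathrm{nr}}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\Alg}{Alg}
\DeclareMathOperator{\Inv}{Inv}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\per}{per}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\SB}{SB}
\DeclareMathOperator{\Gr}{Gr}

\title{Noether's problem and cohomological invariants\\
of algebras of small exponent}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
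\noindent
Let $k$ be a field of characteristic zero containing all roots of
unity, and let $V$ be a generically free representation of a linear
algebraic group $G$ over $k$. The unramified cohomology of $k(V)^G$
obstructs a positive answer to Noether's problem for $G$. We prove
that it is trivial in degree $d$ for $G=SL_n/\mu_e$ whenever
$e^{d+1}$ divides $n$, and for $G=PSp_n$ or $PGO_n$ whenever
$2^{d+1}$ divides $n$. In the same range we determine all cohomological
invariants of central simple algebras of degree $n$ and exponent
dividing $e$: they are the linear combinations of divided powers of
the Brauer class. Both results rest on the fact that the index of an
algebra of exponent $e$ can be reduced to a divisor of $e^d$ without
killing any Galois cohomology class of degree at most $d$.
\end{abstract}

\section{Introduction}

Let $k$ be a field of characteristic zero containing all roots of
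unity, $G$ a linear algebraic group over $k$, and $V$ a generically
free representation of $G$. Up to stable isomorphism the field
$k(V)^G$ does not depend on $V$. Noether's problem, in its stable
form, is to decide whether this field is stably rational over $k$.
Write $H^d(F)=H^d(F,\Q/\Z)$ for a field $F\supset k$. If the answer is
positive, then the unramified cohomology group
$H^d_\nr(k(V)^G/k)$ consists of the constants $H^d(k)$ for every $d$.
See \cite{CTS} for a survey.

Unramified classes are special cases of cohomological invariants in
the sense of Serre \cite{GMS}. We study both for the group
$GL_n/\mu_e$ and its relatives. The torsors of $GL_n/\mu_e$ over $F$
are the central simple algebras of degree $n$ and exponent dividing
$e$, so they form the set
\[
\Alg_{n,e}(F)=\{\alpha\in\Br(F): e\alpha=0,\ \ind\alpha\mid n\}.
\]
For $e=2$ and $n$ even, the invariant field is stably isomorphic to
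those of $PSp_n$ and $PGO_n$, that is, to the centers of the generic
algebras with involution.

One family of invariants is evident. By the Merkurjev--Suslin theorem,
a class $\alpha$ killed by $e$ is a sum $s_1+\cdots+s_l$ of symbols in
$K_2^M(F)/e$. Its divided powers
\begin{equation}\label{eq:gamma}
\gamma_i(\alpha)=\sum_{j_1<\cdots<j_i}s_{j_1}\cdots s_{j_i}
\in K^M_{2i}(F)/e
\end{equation}
depend only on $\alpha$ (see \cite{Ka,Vi} and Lemma \ref{l:gamma}).
The problem is whether there are other invariants, and in particular
whether there are non-constant unramified ones. Here is what is known.

\begin{theorem}[Bogomolov \cite{Bo}, Merkurjev \cite{Me2}]\label{t:low}
Let $k$ be algebraically closed and $G$ be connected and reductive.
Then $H^2_\nr(k(V)^G/k)=0$. If the commutator subgroup of $G$ is
simple, then $H^3_\nr(k(V)^G/k)=0$ as well.
\end{theorem}

\begin{theorem}[Saltman \cite{Sa}, Saltman and Tignol \cite{ST}]
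Let $n$ be even and not divisible by $16$. If $G=PSp_n$ or $PGO_n$,
then $k(V)^G$ is retract rational over $k$. In particular its
unramified cohomology is constant.
\end{theorem}

\begin{theorem}[Baek and Merkurjev \cite{BM}]\label{t:BM}
Let $m\le3$. The invariants of $\Alg_{2^m,2}$ with coefficients in
$\Z/2$ form a free $H^*(k,\Z/2)$-module with basis
$\gamma_0,\ldots,\gamma_m$.
\end{theorem}

\begin{theorem}[Vial \cite{Vi}]\label{t:Vial}
Let $p$ be a prime. An invariant with values in $H^d(-,\Z/p)$ which is
defined on all Brauer classes killed by $p$, with no bound on the
index, is a linear combination of divided powers.
\end{theorem}

The invariants of degree $3$ of $\Alg_{n,e}$ are also known for all
$n$ and $e$ \cite{LaM}. Thus the earlier results concern small $d$,
small $n$, or unbounded index. As far as we know, the invariants and
the unramified classes of a given degree $d\ge4$ had not been
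determined for algebras of exponent $2$ and any degree $2^m\ge16$.

We answer both questions in every degree $d$, as soon as $n$ is
divisible by $e^{d+1}$.

\begin{theorem}\label{t:inv}
Let $e\ge2$, $d\ge0$, and assume that $e^{d+1}$ divides $n$. Then every
invariant $x\colon\Alg_{n,e}\to H^d$ over $k$ can be written uniquely as
\[
x(\alpha)=c_0+\sum_{1\le i\le d/2}\gamma_i(\alpha)\cdot c_i
\]
with $c_i\in H^{d-2i}(k)$, and $ec_i=0$ for $i\ge1$. In particular, if
$k$ is algebraically closed and $d>0$, the group of invariants of
degree $d$ is zero for $d$ odd and is cyclic of order $e$ for $d$ even.
\end{theorem}

\begin{theorem}\label{t:nr}
Let $G=(G_1\times\cdots\times G_m)/C$, where each $G_i$ is one of the
groups $GL_{n_i}$, $SL_{n_i}$, $Sp_{n_i}$, $O_{n_i}$, and $C$ is a
finite subgroup of the product consisting of tuples of scalar matrices.
Assume that $C$ is killed by $e$ and that $e^{d+1}$ divides every
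$n_i$. Then
\[
H^d_\nr(k(V)^G/k)=H^d(k).
\]
This applies to $SL_n/\mu_e$ if $e^{d+1}\mid n$, and to $PSp_n$ and
$PGO_n$ if $2^{d+1}\mid n$.
\end{theorem}

Let us indicate why the bound on the index matters. Without it, one
reaches any Brauer class from $0$ by adding one symbol at a time, and
one can follow the value of an invariant along the way. With the
bound, this path is not available: the partial sums may have much
larger index than the class itself, and the invariant is not defined
on them. The next theorem removes the difficulty.

\begin{theorem}\label{t:field}
Let $F\supset k$ be a field and $d\ge0$. There is a field extension
$F'/F$ such that
\begin{enumerate}
\item[{\rm(i)}] $H^j(F)\to H^j(F')$ is injective for all $j\le d$;
\item[{\rm(ii)}] $\ind\alpha$ divides $(\per\alpha)^d$ for all
$\alpha\in\Br(F')$.
\end{enumerate}
\end{theorem}

The field $F'$ is a tower of function fields, in the manner of
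Merkurjev \cite{Me1}. Injectivity at each stage comes from (a) the
reduction of a cohomology class to a symbol, an idea of Orlov, Vishik
and Voevodsky \cite{OVV}, (b) Rost's norm varieties together with the
degree formula of Levine and Morel \cite{LM}, and (c) a computation in
the Morava $K$-theory of a generalized Severi--Brauer variety. That
Morava $K$-theory controls Galois cohomology in a range of degrees is a
known principle; see Sechin and Semenov \cite{SS}. The new point is (c).
The $e$-th Adams operation applied to the tautological bundle gives a
class defined over the base field, and for $e$ a power of $p$ it raises
Chern classes to the power $e^d$ in Morava $K$-theory of height $d$.
Once Theorem \ref{t:field} is proved, we conclude with a difference
operator of the kind used by Vial \cite{Vi} and Garrel \cite{Ga}.

Some hypothesis on $n$ is needed in Theorem \ref{t:inv}. For $n=e=4$
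and $k$ algebraically closed, the invariant of degree $4$ found by
Rost, Serre and Tignol \cite{RST} is non-zero on a generic biquaternion
algebra, while $\gamma_2$ modulo $4$ vanishes there. We do not claim
that our bound is optimal. The problem remains open outside the stated
range; in particular we obtain nothing for $PGL_n$, where $e=n$. Nor do
we decide whether the fields in Theorem \ref{t:nr} are stably rational.

Section 2 collects the results that we quote. Theorem \ref{t:field} is
proved in Section 3, Theorem \ref{t:inv} in Section 4, and Theorem
\ref{t:nr} in Section 5.

\begin{notation}
All fields contain $k$. We fix a compatible system of roots of unity
and omit Tate twists. The graded group $H^*(F)$ is a module over the
Milnor ring $K^M_*(F)$, and $H^j(F)=0$ for $j<0$. The index and the
period of a Brauer class $\alpha$ are $\ind\alpha$ and $\per\alpha$.
Varieties are integral. A field is $p$-special if all its finite
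extensions have $p$-power degree.

If $\cA$ is a functor from field extensions of $k$ to sets, an
invariant of degree $d$ of $\cA$ is a natural transformation
$\cA\to H^d$. These form a group $\Inv^d(\cA)$. The invariants of a
group $G$ are those of $H^1(-,G)$. We write $\cH^d$ for the Zariski
sheaf associated with \'etale cohomology of degree $d$ with
coefficients in $\Q/\Z$. If $X$ is a smooth $F$-variety, then
$H^0(X,\cH^d)$ is the group of classes in $H^d(F(X))$ with no residue
along the divisors of $X$. It equals $H^d_\nr(F(X)/F)$ if $X$ is also
projective \cite{CT}.
\end{notation}

\section{Preliminaries}

We begin with three theorems on Galois cohomology.

\begin{theorem}[Merkurjev--Suslin \cite{MS1}, Rost, Voevodsky \cite{Vo}]
\label{t:BK}
The norm residue map $K^M_j(F)/e\to H^j(F,\Z/e)$ is bijective for all
$j$ and $e$.
\end{theorem}

Consequently $H^j(F,\Z/e)$ is the $e$-torsion subgroup of $H^j(F)$.
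Moreover the $e$-torsion of $\Br(F)$ is $K_2^M(F)/e$, and a symbol in
this group has index dividing $e$.

\begin{theorem}[Rost; see {\cite[Theorem 1.21]{SJ}}]\label{t:norm}
Let $F$ be $p$-special, $d\ge2$, and let $s\in H^d(F,\Z/p)$ be a
non-zero symbol. There is a smooth projective geometrically integral
$F$-variety $R$ of dimension $p^{d-1}-1$ such that $s_{F(R)}=0$, and
such that $R_E$ has a closed point of degree prime to $p$ for every
extension $E/F$ with $s_E=0$.
\end{theorem}

\begin{theorem}[Merkurjev and Suslin \cite{MS2}; \cite{OVV} for $p=2$]
\label{t:ker}
Let $d\ge2$ and let $s\in H^d(F,\Z/p)$ be a symbol. A class in
$H^d(F,\Z/p)$ which vanishes over every extension $E/F$ with $s_E=0$ is
a multiple of $s$.
\end{theorem}

Next let $\Omega^*$ be algebraic cobordism and $\mathbb{L}$ the Lazard
ring.

\begin{theorem}[Levine and Morel {\cite[Chapter 4]{LM}}]\label{t:LM}
\leavevmode
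\begin{enumerate}
\item[$(1)$] $\Omega^*(\Spec F)=\mathbb{L}$, compatibly with field
extensions. For a finite extension $E/F$, the class of $\Spec E$ is
$[E:F]$.
\item[$(2)$] Let $X$ be a smooth projective variety. Choose a
projective resolution $\tilde Z\to Z$ of each closed subvariety
$Z\subsetneq X$, and let $M\subset\Omega^*(X)$ be the
$\mathbb{L}$-submodule generated by the classes $[\tilde Z\to X]$. Then
$\Omega^*(X)=\mathbb{L}\cdot1+M$. If $X'$ is a smooth projective
variety and $X'\to X$ is dominant and generically finite of degree $m$,
then $[X'\to X]-m\cdot1\in M$.
\end{enumerate}
\end{theorem}

\begin{theorem}[Rost, Totaro
{\cite[Part I, Sections 11--12 and Appendix C]{GMS}}]\label{t:RT}
Let $G$ be a linear algebraic group over $F$.
\begin{enumerate}
\item[$(1)$] Let $x$ be an invariant of degree $d$ of $G$ over $F$, and
$T$ a $G$-torsor over a smooth $F$-variety $X$. The value $u$ of $x$ on
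the generic fiber of $T$ lies in $H^0(X,\cH^d)$, and $x(T_z)=z^*u$ for
every extension $E/F$ and every $z\in X(E)$.
\item[$(2)$] Let $U\to X$ be a $G$-torsor, where $U$ is open in a
representation of $G$ and has complement of codimension at least $2$.
Then $x\mapsto u$ is a bijection from the invariants of degree $d$ onto
$H^0(X,\cH^d)$.
\end{enumerate}
\end{theorem}

The remaining three lemmas are standard, and we include their short
proofs.

\begin{lemma}\label{l:spec}
Let $X$ be a smooth $F$-variety. If a class in $H^d(F)$ vanishes over
$F(X)$, it vanishes over the residue field of every point of $X$.
\end{lemma}

\begin{proof}
A regular system of parameters joins $F(X)$ to the residue field by a
chain of discrete valuations trivial on $F$. For each of them, the
cohomology of the residue field injects into that of the completion.
\end{proof}

\begin{lemma}\label{l:gamma}
The class \eqref{eq:gamma} depends only on $\alpha\in K_2^M(F)/e$, and
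\[
\gamma_i(\alpha+\{a,b\})=\gamma_i(\alpha)+\{a,b\}\gamma_{i-1}(\alpha)
\qquad(i\ge1).
\]
\end{lemma}

\begin{proof}
Let $P$ be the free abelian group on the set $F^\times$. As $-1$ is an
$e$-th power, $\{a,a\}=\{a,-1\}$ is zero modulo $e$. Hence
$K^M_*(F)/e=\Lambda^*P/I$, where the ideal $I$ is generated by $e$ and
the elements $[ab]-[a]-[b]$ and $[a]\wedge[1-a]$. For $z\in\Lambda^2P$
put $\gamma_i(z)=z^i/i!$. If $w\in\Lambda^2P$ is decomposable, then
$w^2=0$, so that $\gamma_i(z+w)=\gamma_i(z)+w\gamma_{i-1}(z)$. This
shows that $\gamma_i(z)$ is integral and is given by
\eqref{eq:gamma}. Since $I\cap\Lambda^2P$ is additively generated by
decomposable elements, it also shows that $\gamma_i$ passes to the
quotient.
\end{proof}

Let $C\subset\Gm^m$ be a finite subgroup, with projections
$\chi_i\colon C\to\Gm$. For $\bn=(n_1,\ldots,n_m)$ define
\[
\cA_{\bn}(F)=\{\alpha\in H^2(F,C):
\ind\chi_{i*}(\alpha)\mid n_i\text{ for }1\le i\le m\}.
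\]
When $m=1$ and $C=\mu_e$, this is $\Alg_{n,e}(F)$.

\begin{lemma}[cf.\ \cite{CR}]\label{l:tors}
Let $G=(GL_{n_1}\times\cdots\times GL_{n_m})/C$. There is a natural
bijection $H^1(F,G)\simeq\cA_{\bn}(F)$.
\end{lemma}

\begin{proof}
Put $Z=\Gm^m$ and $P=\prod_iPGL_{n_i}$. Then $G$ is a central extension
of $P$ by the split torus $Z/C$. By Hilbert's Theorem 90, $H^1(F,G)$
injects into $H^1(F,P)$, and its image is the kernel of
\[
H^1(F,P)\to H^2(F,Z)\to H^2(F,Z/C).
\]
The first arrow identifies $H^1(F,P)$ with the set of tuples of Brauer
classes whose $i$-th member has index dividing $n_i$. The kernel of the
second arrow is $H^2(F,C)$, again by Theorem 90.
\end{proof}

\section{Proof of Theorem \ref{t:field}}

Fix a prime $p$ and an integer $d\ge2$. Give $\mathbb{F}_p[v]$ the
grading with $\deg v=1-p^d$. It carries the Honda formal group law of
height $d$, a graded law whose $p$-series is
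\begin{equation}\label{eq:honda}
[p](x)=v\,x^{p^d}
\end{equation}
(see \cite[Appendix 2]{Ra}). Put
\[
h(X)=\Omega^*(X)\otimes_{\mathbb{L}}\mathbb{F}_p[v].
\]
This oriented cohomology theory is connective Morava $K$-theory. For a
smooth projective $F$-variety $X$, write
$\pi_X\colon h(X)\to h(\Spec F)=\mathbb{F}_p[v]$ for the push-forward,
and $[X]=\pi_X(1)$. The grading shows that
\begin{equation}\label{eq:gap}
[X]=0\quad\text{if }0<\dim X<p^d-1.
\end{equation}

\begin{prop}\label{p:deg}
Let $Y$ be a smooth projective geometrically integral $F$-variety such
that $\pi_{Y_E}\ne0$ for every extension $E/F$. Then the map
$H^d(F,\Z/p)\to H^d(F(Y),\Z/p)$ is injective.
\end{prop}

\begin{proof}
Suppose that $u\ne0$ lies in the kernel.

\medskip
Step 1. We make $u$ a non-zero symbol. By Theorem \ref{t:BK}, $u$ is a
sum of symbols. Among all extensions $E/F$ with $u_E\neq0$ and all
expressions $u_E=s_1+\cdots+s_l$ as a sum of symbols, choose one with
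$l$ minimal. Over any extension of $E$ which splits $s_l$, the class
$u$ is a sum of $l-1$ symbols, so it is zero. By Theorem \ref{t:ker},
$u_E$ is a multiple of $s_l$, and thus is a symbol $s$.

Extensions of degree prime to $p$ do not kill $s$, so we may assume that
$E$ is $p$-special. Let $R$ be the variety attached to $s$ by Theorem
\ref{t:norm}. In the rest of the proof all varieties are over $E$.

\medskip
Step 2. We show that $\pi_R=0$. By Theorem \ref{t:LM}, the image of
$\pi_R$ is generated by $[R]$ and the classes $[\tilde Z]$ of
resolutions of subvarieties $Z\subsetneq R$. Since $\dim R<p^d-1$,
those of positive dimension vanish by \eqref{eq:gap}. If $Z$ is a
closed point, its residue field splits $s$ by Lemma \ref{l:spec}. Its
degree is therefore divisible by $p$, and $[Z]=0$.

\medskip
Step 3. We show that $\pi_X=0$ for every smooth projective variety $X$
with $s_{E(X)}=0$, by induction on $\dim X$.

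If $Z\subsetneq X$ is a closed subvariety, then $s_{E(Z)}=0$ by Lemma
\ref{l:spec}, and so $[\tilde Z]=0$ by induction. Hence $\pi_X$ kills
the image in $h(X)$ of the module $M$ of Theorem \ref{t:LM}. It remains
to see that $[X]=0$.

By Theorem \ref{t:norm}, $R$ has a point over an extension of $E(X)$ of
some degree $m$ prime to $p$. Resolution of singularities gives a
smooth projective model $X'$ of this extension with morphisms $X'\to X$
and $X'\to R$. The first morphism and Theorem \ref{t:LM} give
$[X']=m[X]$. The second one and Step 2 give $[X']=0$. Thus $[X]=0$.

\medskip
Since $u$ vanishes over $F(Y)$, Step 3 applies to $X=Y_E$. This
contradicts the hypothesis.
\end{proof}

Let $A$ be a central simple $F$-algebra of degree $N$, and let
$0<r<N$. The generalized Severi--Brauer variety $\SB_r(A)$ is the twist
of the Grassmannian $\Gr(r,N)$ by the $PGL_N$-torsor of $A$. It has a
point over $E$ if and only if $\ind A_E$ divides $r$
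\cite[Proposition 1.17]{KMRT}.

\begin{prop}\label{p:adams}
Let $e$ be a power of $p$ with $e[A]=0$ in $\Br(F)$, and assume that
$e^d$ divides $N-r$. Then $\pi_Y\ne0$ for $Y=\SB_r(A)$.
\end{prop}

\begin{proof}
Step 1. We construct a class in $K_0(Y)$. Put $G=GL_N/\mu_e$. By Lemma
\ref{l:tors}, $A$ comes from a $G$-torsor $T$, and $Y$ is the twist of
$\Gr(r,N)$ by $T$. Choose a finite extension $L/F$ and a trivialization
of $T_L$. This identifies $Y_L$ with the Grassmannian over $L$.

Let $S$ be the dual of the tautological subbundle of rank $r$ on
$\Gr(r,N)$. By Newton's formula, the Adams operation $\psi^e[S]$ is an
integral linear combination of the classes of the bundles
\[
\Lambda^{i_1}S\otimes\cdots\otimes\Lambda^{i_l}S,
\qquad i_1+\cdots+i_l=e.
\]
Each of these is $GL_N$-equivariant, and a scalar $t$ acts on it by
$t^{-e}$. So it is $G$-equivariant, and twisting it by $T$ gives a
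vector bundle on $Y$. We obtain $\xi\in K_0(Y)$ with
$\xi_L=\psi^e[S]$.

\medskip
Step 2. We compute the Chern class $c_r(\xi)\in h(Y)$ over $L$. Put
$w=(e^d-1)/(p^d-1)$. Iterating \eqref{eq:honda} gives
$[e](x)=v^wx^{e^d}$. Let $x_1,\ldots,x_r$ be the Chern roots of $S$ in
the theory $h$. As $\psi^e$ raises line bundles to the $e$-th tensor
power, the Chern roots of $\psi^e[S]$ are the $[e](x_i)$. By the
splitting principle,
\[
c_r(\xi)_L=\prod_{i=1}^r[e](x_i)=v^{wr}\,c_r(S)^{e^d}.
\]

\medskip
Step 3. Write $N-r=qe^d$ and put $z=c_r(\xi)^q\in h(Y)$. Then
\[
z_L=v^{wrq}\,c_r(S)^{N-r}.
\]
Here $c_r(S)^{N-r}$ is the top Chern class of $S^{\oplus(N-r)}$. Any
$N-r$ independent linear forms on $L^N$ define a section of this
bundle. It vanishes transversally at a single rational point, namely
the common kernel of the forms. Hence $\pi_{Y_L}(z_L)=v^{wrq}$.
Push-forward commutes with the base change from $F$ to $L$, so
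$\pi_Y(z)=v^{wrq}\ne0$.
\end{proof}

We can now prove Theorem \ref{t:field}. From here on $d\ge0$ is
arbitrary. For $d=0$ an algebraic closure of $F$ will do, so let
$d\ge1$.

\medskip
Step 1. Let $\alpha\in\Br(F)$ have period $e$, a power of a prime $p$.
We find an extension $F_\alpha/F$ which satisfies (i) and over which
the index of $\alpha$ divides $e^d$.

Let $A$ be the division algebra in the class $\alpha$. Its degree $N$
is a power of $p$. If $N\le e^d$, take $F_\alpha=F$. Otherwise take
$F_\alpha=F(Y)$ with $Y=\SB_{e^d}(A)$. The condition on the index holds
because $Y$ has a point over $F(Y)$.

For $j\le1$ the map $H^j(F)\to H^j(F(Y))$ is injective, since $Y$ is
geometrically integral. Let $2\le j\le d$. The variety $Y$ has a point
over a splitting field of $A$ of degree $N$. By Lemma \ref{l:spec} and
a transfer argument, the kernel in degree $j$ is killed by $N$. So it
suffices to treat $H^j(F,\Z/p)$. Now $e^j$ divides $N-e^d$. Therefore
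Proposition \ref{p:adams}, with height $j$, applies to $A_E$ for every
extension $E/F$. Proposition \ref{p:deg} gives the injectivity.

\medskip
Step 2. Well-order the classes of prime power period in $\Br(F)$. Apply
Step 1 to their images one after another, taking unions at limit
ordinals, and call the resulting field $F_1$. Galois cohomology
commutes with directed unions of fields, so $F_1/F$ satisfies (i).
Construct $F_{i+1}$ from $F_i$ in the same way, and put
$F'=\bigcup_iF_i$. Then $F'/F$ satisfies (i).

A class of prime power period $e$ over $F'$ comes from a class of
period $e$ over some $F_i$. Its index over $F_{i+1}$, and hence over
$F'$, divides $e^d$. Property (ii) follows by primary decomposition.
\qed

\section{Proof of Theorem \ref{t:inv}}

We first work with the functor $\cA_{\bn}$ of Section 2, which will be
needed again in Section 5. Assume that $C$ is killed by $e$ and that $e$
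divides every $n_i$. Put $\bn/e=(n_1/e,\ldots,n_m/e)$.

For a homomorphism $\iota\colon\mu_e\to C$ and $a,b\in F^\times$, let
$(a,b)_\iota\in H^2(F,C)$ be the image of the symbol
$\{a,b\}\in H^2(F,\mu_e)$. These classes generate $H^2(F,C)$; to see
this, write $C$ as a product of cyclic groups and apply Theorem
\ref{t:BK} to each factor. The class $\chi_{i*}(a,b)_\iota$ is a
multiple of $\{a,b\}$, so its index divides $e$. Hence
$\alpha+(a,b)_\iota\in\cA_{\bn}(F)$ for all $\alpha\in\cA_{\bn/e}(F)$.

\begin{lemma}\label{l:D}
For $x\in\Inv^d(\cA_{\bn})$ there is a unique
$D_\iota x\in\Inv^{d-2}(\cA_{\bn/e})$ such that
\begin{equation}\label{eq:D}
x\bigl(\alpha+(a,b)_\iota\bigr)
=x(\alpha)+\{a,b\}\cdot(D_\iota x)(\alpha)
\end{equation}
for all fields $F$, all $\alpha\in\cA_{\bn/e}(F)$ and all
$a,b\in F^\times$. It is killed by $e$.
\end{lemma}

\begin{proof}
Fix $F$ and $\alpha$. For extensions $E/F$ and $a,b\in E^\times$, the
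rule $(a,b)\mapsto x(\alpha_E+(a,b)_\iota)$ is an invariant of
$\mu_e\times\mu_e$ over $F$. Apply Theorem \ref{t:RT}(1) to the Kummer
torsor over $X=\Spec F[s^{\pm1},t^{\pm1}]$. By homotopy invariance and
localization,
\[
H^0(X,\cH^d)=H^d(F)\oplus\{s\}H^{d-1}(F)\oplus\{t\}H^{d-1}(F)
\oplus\{s,t\}H^{d-2}(F),
\]
and the coefficients are recovered by taking residues. So there are
unique classes $u_0,\ldots,u_3\in H^*(F)$ with
\[
x\bigl(\alpha_E+(a,b)_\iota\bigr)=u_0+\{a\}u_1+\{b\}u_2+\{a,b\}u_3
\]
for all $E$, $a$, $b$. Over $E=F(s,t)$, the left side equals
$x(\alpha)_E$ when $(a,b)$ is one of $(1,1)$, $(s,1)$, $(1,t)$,
$(s^e,t)$. This gives in turn $u_0=x(\alpha)$, $u_1=0$, $u_2=0$ and
$eu_3=0$. Put $(D_\iota x)(\alpha)=u_3$. The uniqueness of $u_3$ shows
that this is natural in $F$.
\end{proof}

\begin{prop}\label{p:const}
Assume that $e^{d+1}$ divides every $n_i$. If $x\in\Inv^d(\cA_{\bn})$
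and $D_\iota x=0$ for all $\iota$, then $x$ is constant.
\end{prop}

\begin{proof}
Let $\alpha\in\cA_{\bn}(F)$, and choose $F'/F$ as in Theorem
\ref{t:field}. Over $F'$, a Brauer class killed by $e$ has index
dividing $e^d$, and $e^d$ divides every $n_i/e$. Therefore
\[
\cA_{\bn/e}(F')=H^2(F',C).
\]
By \eqref{eq:D}, the function $x$ on the group $H^2(F',C)$ is unchanged
by translation by any $(a,b)_\iota$. These elements generate the group.
So $x(\alpha)$ and $x(0)_F$ have the same image in $H^d(F')$. By
property (i) of $F'$, they are equal.
\end{proof}

Now take $m=1$ and $C=\mu_e$, and let $D$ be the operator attached to
the identity of $\mu_e$. Every $(a,b)_\iota$ has the form $\{a^j,b\}$
with $j$ depending only on $\iota$, so every $D_\iota$ is a multiple of
$D$. For $i\ge1$ and $c\in H^{d-2i}(k)$ with $ec=0$, the product
$\gamma_i\cdot c$ is an invariant of degree $d$. Lemma \ref{l:gamma}
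gives
\begin{equation}\label{eq:Dgamma}
D(\gamma_i\cdot c)=\gamma_{i-1}\cdot c,
\end{equation}
where $\gamma_0\cdot c$ is the constant $c$.

We prove the existence of the expansion in Theorem \ref{t:inv} by
induction on $d$. Let $x\in\Inv^d(\Alg_{n,e})$. If $d\le1$, then $Dx=0$
for reasons of degree, and $x$ is constant by Proposition
\ref{p:const}.

Let $d\ge2$. Since $e^{d-1}$ divides $n/e$, the induction hypothesis
applies to $Dx\in\Inv^{d-2}(\Alg_{n/e,e})$. It gives
\[
Dx=\sum_{1\le i\le d/2}\gamma_{i-1}\cdot c_i,
\qquad c_i\in H^{d-2i}(k),
\]
with $ec_i=0$ for $i\ge2$. The class $c_1=(Dx)(0)$ is killed by $e$ by
Lemma \ref{l:D}. By \eqref{eq:Dgamma}, the operator $D$ kills
$x-\sum_{i\ge1}\gamma_i\cdot c_i$. This difference is then a constant
$c_0$ by Proposition \ref{p:const}.

For uniqueness, observe that $D^ix$ is defined for $i\le d/2$, because
$e^i$ divides $n$. In any expansion of $x$ we have $c_i=(D^ix)(0)$ by
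\eqref{eq:Dgamma}. The last assertion of the theorem follows from
$H^0(k)=\Q/\Z$ and the vanishing of $H^j(k)$ for $j>0$ when $k$ is
algebraically closed. \qed

\section{Proof of Theorem \ref{t:nr}}

Step 1. We reduce to the case where every $G_i$ is $GL_{n_i}$.

Put $\tilde G=(GL_{n_1}\times\cdots\times GL_{n_m})/C$. According as
$G_i$ is $GL_{n_i}$, $SL_{n_i}$, $Sp_{n_i}$ or $O_{n_i}$, let $W_i$ be
\[
0,\qquad\Lambda^{n_i}(k^{n_i}),\qquad\Lambda^2(k^{n_i}),\qquad
\mathrm{Sym}^2(k^{n_i}).
\]
Then $G_i$ is the stabilizer of a $k$-point in the open
$GL_{n_i}$-orbit of $W_i$. The group $C$ acts on $W_i$ by scalars and
fixes this point, so it acts trivially. Thus $W=\bigoplus_iW_i$ is a
representation of $\tilde G$ with an open orbit $\tilde G/G$. If $V$ is
a generically free representation of $\tilde G$, then
\[
k(V)^G\simeq k(V\times\tilde G/G)^{\tilde G}=k(V\oplus W)^{\tilde G}.
\]
The last field is rational over $k(V)^{\tilde G}$ by the no-name lemma
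\cite[Section 3]{CTS}. Stably isomorphic fields have the same
unramified cohomology. So we may assume that $G=\tilde G$.

\medskip
Step 2. Choose a torsor $U\to X$ as in Theorem \ref{t:RT}(2), and a
smooth projective variety $\bar X$ containing $X$ as a dense open
subset. (One may take $X$ quasi-projective.) Let
\[
u\in H^d_\nr(k(X)/k)=H^0(\bar X,\cH^d).
\]
By Theorem \ref{t:RT} and Lemma \ref{l:tors}, $u$ is the value of an
invariant $x\in\Inv^d(\cA_{\bn})$ on the generic torsor.

We claim that, for every field $F$, all values of $x$ over the rational
function field $E=F(s,t)$ lie in $H^d(F)$. Indeed, any $G$-torsor over
$E$ is the fiber of $U\to X$ at some point $z\in X(E)$
\cite[Part I, Section 5]{GMS}, and the value of $x$ on it is $z^*u$.
Since $\bar X$ is proper, $z$ extends to a morphism to $\bar X$ from
the spectrum of the local ring of any prime divisor of
$\mathbb{P}^2_F$. Hence $z^*u$ lies in
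$H^0(\mathbb{P}^2_F,\cH^d)=H^d(F)$.

\medskip
Step 3. Let $\alpha\in\cA_{\bn/e}(F)$ and $\iota\colon\mu_e\to C$. By
Step 2 and \eqref{eq:D}, the class $\{s,t\}\cdot(D_\iota x)(\alpha)$
comes from $H^d(F)$. Taking residues at $s=0$ and $t=0$, we get
$(D_\iota x)(\alpha)=0$. By Proposition \ref{p:const}, $x$ is constant.
Therefore $u\in H^d(k)$. \qed

\end{document}
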